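\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bb}{\mathsf b}
\newcommand{\ww}{\mathsf w}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\TT}{\mathcal T}
\newcommand{\tG}{\widetilde G}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{The Gibbs measures for domino tilings of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
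We determine all Gibbs measures for domino tilings of the plane, with no assumption of translation invariance. An extremal measure is one of the known translation invariant measures, or a point mass at a herringbone tiling, or a member of one of two explicit infinite dimensional families. The measures in these families are determinantal. Their kernel is a double contour integral that depends on three integers and four sets of Thoma parameters.

\textbf{Keywords}: Determinantal point processes. Domino tilings. Gibbs measures. Total positivity.
\end{abstract}

\section{Introduction}

In \cite{BD} Borodin and Duits found a new determinantal process at a tacnode of the growth model of \cite{BF}. It joined the sine, Airy, Pearcey and GUE minor processes on the list of local limits of random tilings. The entries on this list were found by analyzing solvable examples, and that method cannot tell whether anything is missing. On the scale of the lattice the question has a precise form. Whatever the domains, a local limit of random tilings away from the boundary is a Gibbs measure on tilings of the plane. So one asks for all Gibbs measures. In this paper we find them for domino tilings.

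The translation invariant Gibbs measures of dimer models were classified by Sheffield \cite{She} and computed by Kenyon, Okounkov and Sheffield \cite{KOS}. For lozenge tilings, Aggarwal \cite{Agg} proved that they describe the local statistics inside a liquid region. For the planar Ising model there are no other Gibbs measures, by the theorem of Aizenman \cite{Aiz} and Higuchi \cite{Hig}. For dimers there are. The theorem of Edrei and Voiculescu \cite{Edr,Voi}, see also \cite{VK,BO}, classifies the Gibbs measures on Gelfand--Tsetlin patterns, which are lozenge tilings of a half plane with a straight wall. There the wall makes the finite systems exactly solvable. Boutillier and de Tili\`ere \cite{BT} constructed, on an infinite minimal graph, a Gibbs measure that is frozen outside an Aztec diamond. We know of no classification in the whole plane without an invariance assumption.

The simplest domino measure that is invariant under no translation is a \emph{pinwheel}. It is a randomly tiled Aztec diamond, surrounded by four frozen brickworks that meet along four rays. Along each ray one can insert a growing random Young diagram, which has parameters as in Thoma's theorem \cite{Tho}. Our main result is that this produces every extremal Gibbs measure, apart from the translation invariant ones and some trivial frozen ones. The double integral studied in \cite{BD} is the one for two Plancherel parameters.

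The difficulty is that there is no formula for the inverse Kasteleyn matrix of a large square with arbitrary boundary conditions. We use its commutators with the translations and with two operators whose coefficients are linear in the coordinates. These commutators are sums of rank one boundary terms, and planarity fixes the signs of the terms. The signs force the commutator with a translation to have rank one in the limit, unless the limit is translation invariant or frozen. They also determine the effect of moving a single boundary vertex. We can then deform the boundary condition into a solvable one, at an arbitrarily small cost near the origin.

The results are stated in Section 2. The proofs are in Section 3.

\section{Statement of results}

We first fix coordinates. Domino tilings are perfect matchings of the square lattice, which we draw diagonally. The black vertices $\bb$ form $\Z^2$ and the white vertices $\ww$ form $(\Z+\frac12)^2$. An edge has \emph{type} $i\in\{1,2,3,4\}$ if $\ww-\bb$ lies in the $i$-th quadrant. Indices $i$ are taken modulo $4$. Fix real numbers $\alpha_1<\alpha_2<\alpha_3<\alpha_4$ and set
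\begin{equation}
K(\ww,\bb)=\alpha_{i+1}-\alpha_i\qquad\text{for an edge of type } i.
\end{equation}
This is a Kasteleyn matrix for the weights $|K|$. Up to gauge equivalence we obtain in this way any positive weights for the two orientations of a domino. The uniform case is $(\alpha_2-\alpha_1)(\alpha_4-\alpha_3)=(\alpha_3-\alpha_2)(\alpha_4-\alpha_1)$.

A probability measure on matchings is a \emph{Gibbs measure} if, given the configuration outside a finite set, the probability of each completion is proportional to its weight. Every Gibbs measure is a unique mixture of extremal ones. We say that a measure has \emph{kernel} $G$ if
\begin{equation}\label{eq:det}
\mathrm{Prob}(\bb_1\ww_1,\dots,\bb_n\ww_n\text{ are dominoes})=\prod_{k}K(\ww_k,\bb_k)\,\det\big[G(\bb_k,\ww_l)\big]_{k,l=1}^n .
\end{equation}
On a finite planar graph this holds with $G=K^{-1}$, see \cite{Ken}.

For $n\in\Z^4$ write $|n|=n_1+\dots+n_4$ and
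\begin{equation}
E_n(u)=\prod_{i=1}^4(u-\alpha_i)^{n_i}.
\end{equation}
We identify the black vertex $(x,y)$ with $\bb=(x,y,-x,-y-1)\in\Z^4$, and its neighbor of type $i$ with $\bb+\ee_i+\ee_{i+1}$. Let $I_i$ be the closed arc of $\R\cup\{\infty\}$ from $\alpha_i$ to $\alpha_{i+1}$. For $z$ in the upper half plane put
\begin{equation}\label{eq:Gz}
G_z(\bb,\ww)=\frac1{2\pi\ii}\int_{\bar z}^{z}E_{\bb-\ww}(u)\,\dd u,
\end{equation}
where the path avoids $I_i$ if $\ww-\bb$ lies in the $i$-th quadrant. This is the kernel of a translation invariant, mixing Gibbs measure $\mu_z$, see \cite{KOS,BCT}.

Call a tiling a \emph{herringbone} if it is invariant under the translation by $(1,0)$ or by $(0,1)$. A herringbone contains no \emph{flip}, that is, no face with two dominoes. So the point mass at a herringbone is a Gibbs measure. Sheffield's theorem \cite{She} says that the $\mu_z$ are extremal, and that they are the only ergodic Gibbs measures with a non-extreme slope. Ergodic measures with an extreme slope are carried by herringbones.

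For $j\in\{1,2\}$ let $\mathcal E_j$ be the set of functions, considered up to a constant factor, of the form
\begin{equation}\label{eq:Phi}
\Phi(u)=\prod_{i=1}^4\left((u-\alpha_i)^{-c_i}\exp\frac{(-1)^{i-j}\gamma_i}{u-\alpha_i}\ \prod_{r=1}^\infty\frac{u-b_{i,r}}{u-a_{i,r}}\right).
\end{equation}
Here $c\in\Z^4$ with $|c|=0$, and $\gamma_i\ge0$. Of the two arcs that end at $\alpha_i$, one is $I_j$ or $I_{j+2}$. The $a_{i,r}$ lie in that arc and the $b_{i,r}$ lie in the other. Their spherical distances to $\alpha_i$ are summable, and a factor $u-\infty$ is read as $1$.

Let $\Gamma$ be a contour around $I_j$ that has $I_{j+2}$ outside, and let $\Gamma'$ be a contour around $I_{j+1}$ that has $I_{j+3}$ outside. Both are oriented counterclockwise, and they cross only at $z$ and $\bar z$. Define
\begin{equation}\label{eq:GPhi}
G_{j,\Phi}(\bb,\ww)=G_z(\bb,\ww)+\frac1{(2\pi\ii)^2}\oint_\Gamma\oint_{\Gamma'}\frac{\Phi(u)E_\bb(u)}{\Phi(v)E_\ww(v)}\,\frac{\dd v\,\dd u}{u-v}.
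\end{equation}
By the residue at $u=v$, this does not depend on $z$.

\begin{theorem}\label{th:family}
For $j\in\{1,2\}$ and $\Phi\in\mathcal E_j$ there is a Gibbs measure $\mu_{j,\Phi}$ with kernel $G_{j,\Phi}$. These measures are extremal and pairwise distinct, and none of them is invariant under a nonzero translation.
\end{theorem}

Our main result is the converse.

\begin{theorem}\label{th:main}
Every extremal Gibbs measure for domino tilings of the plane is a measure $\mu_z$, or the point mass at a herringbone, or a measure $\mu_{j,\Phi}$.
\end{theorem}

In particular we obtain an analogue of the theorem of Aizenman and Higuchi.

\begin{corollary}\label{cor:AH}
If the flips almost surely have positive upper density under a Gibbs measure, then it is a mixture of the $\mu_z$, and hence translation invariant.
\end{corollary}

\begin{remark}
The pinwheels are the case $\Phi=E_{-c}$. Formulas of the type \eqref{eq:GPhi} with rational $\Phi$ are known for the Aztec diamond \cite{CJY,BT}. In the proof, $a_{i,r}$ and $b_{i,r}$ arise from the long rows and columns of four Young diagrams, and $\gamma_i$ from their remaining boxes, as in the work of Vershik and Kerov \cite{VK}.
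\end{remark}

\begin{remark}
After a M\"obius transformation we may take $(\alpha_1,\dots,\alpha_4)=(0,\varepsilon,\varepsilon^{-1},\infty)$. For $j=1$, $\gamma_1=\gamma_4=t$ and all other parameters trivial, we get $\Phi(u)={\rm e}^{t(u+1/u)}$. Up to the choice of the monomials $E_\bb$ and $E_\ww$, the integrand in \eqref{eq:GPhi} is then the one from which the tacnode kernel is derived in \cite{BD}. We treat only the square lattice. We do not classify Gibbs measures for lozenges or for the continuous limit models.
\end{remark}

\section{Proofs}

A cyclic shift of the indices $i$ rotates the lattice by a right angle, so each statement below has four rotated versions. A real M\"obius transformation of $u$ changes $K$ only by a gauge. We may therefore assume that the points of $\R\cup\{\infty\}$ under discussion are finite.

\subsection{Squares and rational functions}

A \emph{square} of size $N$ is a subgraph $\Lambda$ that has a perfect matching and consists of all vertices in $[-N,N]^2$ and some of the $8N+4$ white vertices on the boundary of $[-N-\frac12,N+\frac12]^2$. We call these $8N+4$ vertices \emph{sites}. Exactly $4N+1$ of them are \emph{present} and the others are \emph{absent}. We write $p$ for a present site and $q$ for an absent one. Let $G$ be the inverse of $K$ on $\Lambda$, extended by zero.

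By backward martingale convergence, an extremal Gibbs measure is the limit of the dimer measures on the squares $\Lambda_N$ cut out by a typical tiling. We study arbitrary sequences of squares. Limits as $N\to\infty$ are taken along a fixed free ultrafilter, so that all bounded sequences converge. The words ``bounded'' and ``for large $N$'' refer to the same ultrafilter.

Let $\mathcal R$ be the real span of the monomials $E_n$ with $|n|=-1$. For $D\in(\Z\cup\{\infty\})^4$ let $L(D)\subset\mathcal R$ be the span of those with $n\ge-D$. It consists of the rational functions that vanish at infinity and have poles only at the $\alpha_i$, of order at most $D_i$. For finite $D$ we call $L(D)$ a \emph{window}. If $|D|=2$ we call it a \emph{cell}. A cell contains four monomials, and any two of them are a basis. We write $\one=(1,1,1,1)$.

A count of dimensions shows that solutions of $K\chi=0$ are the same as linear functionals on $\mathcal R$, through $\chi(\bb)=\chi(E_\bb)$. The same holds for $\chi K=0$, with $\chi(\ww)=\chi(E_{-\ww})$. A solution in a large box is a functional on a large window. We write $\|\chi\|$ for the norm on a fixed window, $\chi\wedge\chi'$ for the determinant of two functionals on a cell, and $(r\chi)(g)=\chi(rg)$. Fix $z$. Then
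\[
\tG=G-G_z\qquad\text{and}\qquad M=(u-v)\tG
\]
are bilinear forms, which we apply to functions $F(u,v)$. For $M$ these must decay quadratically in each variable.

For any $k$, the points of $\Z^4$ with $|\bb|=-1$, $\bb_1+\bb_3=k$ and $|\ww|=1$, $\ww_1+\ww_3=k+1$ form a copy of our lattice, which we call a \emph{layer}. Domino shuffling (urban renewal, see \cite{Pro,BCT}) takes a layer to the next one. Performed in a bounded region, it turns $\Lambda$ into a planar graph with the same boundary that contains any given finite part of any layer. It preserves the entries of $K^{-1}$ between untouched vertices, the functional attached to a solution, and formula \eqref{eq:Gz}. Hence \eqref{eq:det} holds in each layer with $G=G_z+\tG$. In particular $\tG$ is uniformly bounded on the \emph{edge monomials} $E_\bb(u)E_{-\ww}(v)$, where $\bb\ww$ is an edge of any layer. Each cell is spanned by the two black vertices of a face in some layer, and also by the two white vertices of such a face.

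Two monomials are neighbors if they lie in a common cell. Put $F_{n,d}=E_n(u)E_{-n-d}(v)$.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item Let $\chi\ne0$ be a functional on $L(D)$. Its support is connected. If $\chi\wedge\chi'=0$ on all cells of $L(D)$, then $\chi'\in\R\chi$. On a window, $\sum_{\rm cells}|\chi\wedge\chi'|$ is comparable to $\|\chi\|\dist(\chi',\R\chi)$.
\item If $B$ is a connected set of black vertices, then the $E_{-\ww}$ with $\ww$ adjacent to $B$ span $L(\sup B+\one)$.
\item Fix $|n|$, $|d|<|D|$ and $n_1$. The $F_{n,d}$ with $d\le D$ and $d_1=D_1$ are nonzero multiples of each other modulo the span of the $F_{n',d'}$ with $d'\le D-\ee_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $L(D)\cap L(D')\neq0$, then $L(D)+L(D')=L(\max(D,D'))$. So a connected set $B$ spans $L(-\inf B)$. This also gives 2, because the white neighbors of $\bb$ span $L(\bb+\one)$.

For 1, let $B$ be a component of the support. A nonzero functional on a cell vanishes on at most one monomial. So from any $n\in B$ with $n_i>-D_i$ we can move within $B$ and lower $n_i$. Hence $B$ spans $L(D)$. If all wedges vanish, then $\chi'/\chi$ is constant on $B$, and so $\chi'\in\R\chi$. Taking for $\chi'$ the product of $\chi$ with the indicator of $B$ shows that $B$ is the whole support. The last claim follows by compactness.

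For 3, use the relations $u-\alpha_k=c(u-\alpha_l)+c'(u-\alpha_1)$ with $k,l\neq1$, in either variable.
\end{proof}

\subsection{Boundary kernels}

Walk counterclockwise around the outer face of $\Lambda$, and let $(v_k)_{k\in\Z}$ be the vertices visited, with period $\Pi$. Choose signs $\sigma_k$ such that $\sigma_k\sigma_{k+1}$ is the sign of $K$ on the edge $v_kv_{k+1}$ if $v_k$ is white, and the opposite sign if $v_k$ is black. Kasteleyn's condition gives $\sigma_{k+\Pi}=-\sigma_k$. For white $v_k$ and black $v_l$ define the \emph{boundary kernels} and their pairing by
\[
\phi_k=\sigma_kG(\cdot,v_k),\qquad \psi_l=\sigma_lG(v_l,\cdot),\qquad \pr{\psi_l}{\phi_k}=\sigma_k\sigma_lG(v_l,v_k).
\]
The \emph{site kernels} are $\phi_p=G(\cdot,p)$ and $\psi_q=(KG)(q,\cdot)$. Up to sign, $\psi_q$ is a positive combination of the one or two consecutive $\psi_l$ at the neighbors of $q$. We insert it at that place in the sequence and extend the pairing bilinearly.

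The next lemma collects standard consequences of planarity. Its second part is the sign rule behind the embeddings of \cite{KLRR}.

\begin{lemma}\label{lem:sign}
\begin{enumerate}
\item $\pr{\psi_l}{\phi_k}\ge0$ for $k<l<k+\Pi$.
\item On each cell, $\phi_k\wedge\phi_{k'}$ has the same weak sign for all $k<k'<k+\Pi$. The same holds for the $\psi_l$.
\item The flow $K(\ww,\bb)\phi_k(\bb)\psi_l(\ww)$ is $\pr{\psi_l}{\phi_k}$ times the mean flow of a random simple path from $v_k$ to $v_l$. In particular $|\phi_k(\bb)\psi_l(\ww)|\le C|\pr{\psi_l}{\phi_k}|$ on the edges of all layers.
\end{enumerate}
\end{lemma}
\begin{proof}
An edge $v_kv_l$ in the outer face with sign $\sigma_k\sigma_l$ preserves Kasteleyn's condition. This gives 1.

Deleting the two black vertices of a face also preserves the condition, since a cycle surrounds both or neither. Up to a fixed factor, the wedge is then the weighted number of matchings of the remaining graph with $v_k$ and $v_{k'}$ deleted. This is the positivity of maximal boundary minors, see \cite[Thm.~2]{Spe}, and it gives 2.

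For 3, the flow divided by the pairing is the difference between the edge probabilities in $\Lambda$ and in $\Lambda\setminus\{v_k,v_l\}$. Superimpose independent matchings of these two graphs. The loops have zero mean flow and a path remains. If the pairing vanishes, then the edge $v_kv_l$ is never used, so adding it changes no probability and the flow is zero.
\end{proof}

Let $A$ and $A'$ be difference operators with $KA=A'K$. Computing $GKAG$ in two ways, we find on $\Lambda\times\Lambda$
\begin{equation}\label{eq:comm}
AG-GA'=\sum_q(GA')(\cdot,q)\otimes\psi_q-\sum_{\bb\notin\Lambda}(GK)(\cdot,\bb)\otimes(AG)(\bb,\cdot).
\end{equation}
Let $\theta_1,\dots,\theta_4$ be $(-1,0),(0,-1),(1,0),(0,1)$. The translation by $\theta_i$ multiplies $E_\bb$ by $\zeta_i=1+m_i/(u-\alpha_i)$, where $m_i=\alpha_i-\alpha_{i+2}$. For this translation we write \eqref{eq:comm} as
\begin{equation}\label{eq:Z}
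Z_i(\bb,\ww):=G(\bb+\theta_i,\ww)-G(\bb,\ww-\theta_i)=\sum_{t\in\TT_i}\phi_t(\bb)\psi_t(\ww).
\end{equation}
As a bilinear form, $Z_i=m_iM/((u-\alpha_i)(\alpha_i-v))$. There are three kinds of terms:
\begin{itemize}
\item[(A)] $\phi_p\otimes\psi_q$ with $q=p+\theta_i$, on the two sides parallel to $\theta_i$;
\item[(B)] $G(\cdot,q-\theta_i)\otimes\psi_q$ with $q$ not a corner, on the side towards which $\theta_i$ points;
\item[(C)] $-K(p,\bb)\,\phi_p\otimes G(\bb+\theta_i,\cdot)$ with $\bb\notin\Lambda$, on the opposite side.
\end{itemize}
Each term is a multiple of a product of two nearby boundary kernels, with no site between them. At least one of the two is a site kernel. The terms of $\TT_i\cup\TT_{i+2}$ follow each other along the walk without crossing.

\emph{The sign $s_i$ of the multiple depends only on $i$, and $s_{i+2}=-s_i$.} Indeed, each term comes from a lattice face outside $\Lambda$ with an edge on the walk. This face is on the right of the walk, so the sign depends only on $\theta_i$ and on the color of the missing vertex. Inspecting the top and bottom sides gives $s_4=-1$ and $s_2=1$ for both colors.

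Let $H_t$ be the flux of the flow of the term $t$ through a dual path that leads from a given face to a part of the boundary away from $t$. By Lemma \ref{lem:sign}(1,3), $H_t$ has one sign for all $t\in\TT_i$ and all faces of all layers. The flux of $Z_1$ through a straight path in the direction $\theta_1$ telescopes. At the boundary it leaves only entries of $G$ on edges, and these are bounded. So for a face of the original layer and a black vertex $\bb$ next to it,
\begin{equation}\label{eq:flux}
\sum_{t\in\TT_1}|H_t|=c\,G\big(\bb,\bb+(2,1,-1,0)\big)+O(1),
\end{equation}
with a constant $c\ne0$ and a uniform error.

We need one more operator. Put
\[
f(u)=\frac{\dd\log\zeta_4}{\dd\log\zeta_3}=\frac{(\alpha_4-\alpha_2)(u-\alpha_1)(u-\alpha_3)}{(\alpha_3-\alpha_1)(u-\alpha_2)(u-\alpha_4)}=\kappa_0+\kappa_2\zeta_2+\kappa_4\zeta_4,\qquad \kappa_2\kappa_4<0 .
\]
Reading the $\zeta_i$ as translations, let $\mathcal D=x+yf$. It acts on $\zeta_3^x\zeta_4^y$ as $\dd/\dd\log\zeta_3$, so it preserves solutions. Comparing coefficients, we get $K\mathcal D=\mathcal D'K$ with
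\[
\mathcal D'=x+\kappa_0y+\kappa_2(y-\tfrac12)\zeta_2+\kappa_4(y+\tfrac12)\zeta_4+\text{const}.
\]
With $\kappa_t=\kappa_i$ for $t\in\TT_i$, formula \eqref{eq:comm} becomes
\begin{equation}\label{eq:D}
\mathcal DG-G\mathcal D'=\sum_{t\in\TT_2\cup\TT_4}y_t\,\kappa_t\,\phi_t\otimes\psi_t .
\end{equation}
Here $y_t$ is the height of $q-\theta_i/2$ for the kinds (A) and (B), and the height of $\bb$ for the kind (C). Note that $s_2\kappa_2$ and $s_4\kappa_4$ have the same sign.

On the top side $y_t$ takes its largest value $N_t$, which is $N+1$ on $\TT_2$ and $N$ on $\TT_4$. Put $\omega_t=\kappa_t(N_t-y_t)/N$. We evaluate \eqref{eq:Z} at $\ww=p$. We also evaluate \eqref{eq:comm} for $A=\mathcal D-(N+1)\kappa_2\zeta_2-N\kappa_4\zeta_4$ at a top site $p$, and then apply $K(q,\cdot)$ for a top site $q$ that is not a corner. At these sites $A'$ acts as multiplication by $x$ plus a constant. The three results are
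\begin{align}
\zeta_i\phi_p&=G(\cdot,p-\theta_i)+\sum_{\TT_i}\phi_t\pr{\psi_t}{\phi_p},\label{eq:I}\\
\big(f+x_p/N+O(1/N)\big)\phi_p&=\sum_{\TT_2\cup\TT_4}\omega_t\,\phi_t\pr{\psi_t}{\phi_p},\label{eq:II}\\
\frac{x_p-x_q}N\,\pr{\psi_q}{\phi_p}&=\sum_{\TT_2\cup\TT_4}\omega_t\pr{\psi_q}{\phi_t}\pr{\psi_t}{\phi_p},\label{eq:III}
\end{align}
where $O(1/N)$ stands for a fixed difference operator divided by $N$.

Call $i$ \emph{admissible} for $p$ if $p-\theta_i\notin[-N,N]^2$. At least three values of $i$ are admissible. Lemma \ref{lem:sign}(1) gives the following.

\smallskip\noindent\textbf{Sign rule.} \emph{The terms on the right of \eqref{eq:III} have one sign. In \eqref{eq:II}, and in \eqref{eq:I} for admissible $i$, the terms on the right are multiples of one sign of the kernels $\phi_k$ in the period that starts at $p$.}\smallskip

For the first term in \eqref{eq:I}, let $p=v_k$ and $p-\theta_i=v_{k\pm2}$. The definition of the signs gives $\sigma_k\sigma_{k\pm2}=\pm s_i$. So $\sigma_k$ times this term is $s_i\phi_{k+2}$ or $s_i\phi_{k-2+\Pi}$, as required.

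Applying $K(q,\cdot)$ instead of evaluating at $p$ gives the analogues of \eqref{eq:I} and \eqref{eq:II} for $\psi_q$, with the same sign rule. Now $i$ is admissible if $q+\theta_i\notin[-N,N]^2$. The extra term is $\sum_{\bb\in\Lambda}K(q,\bb)G(\bb+\theta_i,\cdot)$. Near the origin it is a multiple of $\psi_q$, which drops out of every use below, or a neighboring kernel with the required sign. The analogue of \eqref{eq:II} needs that $q$ is not a corner. We call all sites \emph{regular} except for absent corners. From now on we omit arguments that only exchange the roles of $\phi$ and $\psi$.

Finally, if $\pr{\psi_q}{\phi_p}\ne0$ we can \emph{exchange} $p$ and $q$, making $p$ absent and $q$ present. The new inverse is
\begin{equation}\label{eq:exch}
G'=G-\phi_p\otimes\psi_q/\pr{\psi_q}{\phi_p}.
\end{equation}
The new kernels at $q$ and $p$ are multiples of $\phi_p$ and $\psi_q$.

\subsection{Degenerate sequences}

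A sequence of squares is \emph{degenerate} if, for each $i$, the limiting probability of the edge of type $i$ at $(x,y)$ is a function of $x$ plus a function of $y$. This is a closed condition. In this subsection $\tG$ denotes the limiting form, defined wherever the limit is finite.

Translations by $n\in\Z^4$ with $|n|=0$ multiply $F(u,v)$ by $T^n=E_n(u)/E_n(v)$. The differences are
\begin{equation}\label{eq:nabla}
\nabla_{ik}=T^{\ee_i-\ee_k}-1=\frac{(\alpha_i-\alpha_k)(u-v)}{(u-\alpha_k)(v-\alpha_i)}.
\end{equation}
Let $\mathcal A$ be the ring spanned by the $T^n$ with $n_1=0$, and let $\Delta=\nabla_{23}\nabla_{34}\nabla_{42}$. The elements of $\mathcal A$ are the trigonometric polynomials on a two dimensional torus. Setting $v=\bar u$ identifies $\C\setminus\R$ with the part $\Delta\ne0$ of this torus.

Call $F$ \emph{generic} if $F(u,\bar u)$ has finitely many non-real zeros. Call a form \emph{negligible} if it vanishes on $\mathcal AF$ for some generic $F$. By \eqref{eq:nabla}, a bounded-at-infinity function of $u$ or of $v$ with poles only at $\alpha_2,\alpha_3,\alpha_4$ lies in $\mathcal A[\Delta^{-1}]$. So for generic $F$ and any $F'$,
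\begin{equation}\label{eq:QF}
QF'\in\mathcal AF\quad\text{for some }Q\in\mathcal A\text{ with the same non-real zeros as }F .
\end{equation}
Hence sums of negligible forms are negligible. Also, multiplying a form by a generic function does not change whether it is negligible.

For an edge monomial $F$, the bounded numbers $\tG(T^nF)$ with $n_1=0$ are the Fourier coefficients of a distribution on the torus. By \eqref{eq:QF}, its restriction to $\C\setminus\R$ is $F(u,\bar u)\mathcal S$ for a distribution $\mathcal S$ that does not depend on $F$. The edge probabilities in each layer are affine functions of those in the previous layer. So $\mathcal S$ is a continuous affine function of the limiting measure.

\begin{lemma}\label{lem:negl}
A sequence is degenerate if and only if $\tG$ is negligible. In that case $\mathcal S=0$.
\end{lemma}
\begin{proof}
Degeneracy means that $\nabla_{13}\nabla_{24}\tG$ vanishes on the edge monomials of one layer, and hence of all layers. Then $\tG$ is negligible and $\mathcal S=0$.

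Conversely, if $\tG$ is negligible then $\mathcal S$ has finite support. A fixed power $\Delta^k$ annihilates the part of our distributions that is carried by $\Delta=0$. So for an edge monomial $F$, the bounded function $n\mapsto\tG(\Delta^kT^nF)$ is a finite combination of characters $T^n(u,\bar u)$ with $u\notin\R$. These characters are nontrivial in both directions of a layer.

The edge probabilities of a Gibbs measure have mean zero against such a character. To see this, average the measure over translations. By Sheffield's theorem, each ergodic component of a limit is mixing or is carried by herringbones. In both cases the average over a large box of the character times the edge indicator tends to zero in $L^1$.

Hence $\Delta^k\tG$ vanishes on edge monomials. Up to a constant and a translation, $(\nabla_{13}\nabla_{24})^3=\Delta\nabla_{12}\nabla_{13}\nabla_{14}$. Finally, a bounded function that is annihilated by a power of $\nabla_{13}\nabla_{24}$ is annihilated by $\nabla_{13}\nabla_{24}$.
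\end{proof}

\begin{lemma}\label{lem:finite}
For a nondegenerate sequence, $\tG$ is finite on $\mathcal R\otimes\mathcal R$.
\end{lemma}
\begin{proof}
Suppose that $\tG$ is finite on all $F_{n,d}$ with $d\le D$. This is true for $D=\one$. We show that a smallest coordinate of $D$, say $D_1$, can be raised by one.

If not, then by Lemma \ref{lem:alg}(3) we have $|G(\bb,\ww)|\to\infty$ for $\ww=\bb+(D_1+1,1,-D_1,0)$ and all $\bb$ in a plane $\bb_1=\text{const}$. Put $\ww'=\bb+\ee_1+\ee_2$ and $\bb'=\ww-\ee_1-\ee_2$. The edges $\bb\ww'$ and $\bb'\ww$ lie in one layer, so $G(\bb,\ww)G(\bb',\ww')$ is bounded by \eqref{eq:det}. Hence $G(\bb',\ww')\to0$ along the whole plane. Since $G_z$ is translation invariant, $\nabla_{24}\tG$ is negligible. This contradicts Lemma \ref{lem:negl}.
\end{proof}

\begin{proposition}\label{prop:deg}
If an extremal Gibbs measure $\mu$ is the limit of a degenerate sequence, then it is some $\mu_z$ or the point mass at a herringbone.
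\end{proposition}
\begin{proof}
For $|d|=2r+2$ put $g_d(n)=\tG((u-v)^rF_{n,d})$. By \eqref{eq:nabla}, the difference of $g_d$ in the direction $\ee_i-\ee_k$ is $g_{d+\ee_i+\ee_k}$, up to a constant factor and a shift. Degeneracy says that $g_{\one+\ee_i+\ee_{i+1}}=0$. So $g_\one$ is constant. Being a difference of a bounded function, it is zero.

Suppose that $g_{2\ee_1}$ is infinite somewhere. The previous proof shows that edges of type $2$ have probability zero on a plane $\bb_1=\text{const}$. As $g_\one=0$, this probability is invariant under $\ee_1-\ee_4$, so it vanishes everywhere.

Suppose instead that $g_{2\ee_1}$ is finite. Its difference $g_{(2,1,0,1)}$ is invariant under $\ee_2-\ee_3$ and $\ee_3-\ee_4$. So $g_{2\ee_1}$ is affine along the vertical lines of the original layer. It is also bounded on one side, by \eqref{eq:flux} and Lemma \ref{lem:alg}(3). Hence $g_{(2,1,0,1)}=0$, and Lemma \ref{lem:alg}(3) gives $g_{(2,1,1,0)}=g_{(2,0,1,1)}=0$. Using the rotated versions, we conclude that either some type of edge never occurs, or all four edge probabilities are positive constants.

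In the first case there are no flips. The matchings of a square are connected by flips \cite{Thu}, so $\mu$ is a point mass. An indicator that is a function of $x$ plus a function of $y$ depends on only one of them. The four indicators are disjoint, so they all depend on the same variable, and the tiling is a herringbone.

In the second case the mean height function is affine with a non-extreme slope. Height differences at distance $R$ have Gaussian tails on the scale $\sqrt R$, uniformly in the boundary condition \cite{CEP}. (The proof uses monotonicity and Azuma's inequality, and applies to all edge weights.) So with high probability the heights on the boundary of a large box are close to affine. By the extension criterion for height functions \cite{Thu}, any given finite piece of a tiling can then be placed at its center. Hence the probability of each such piece is bounded below, uniformly in its position.

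Consider the minor of $G$ on the vertices of a shortest path from $\bb$ to $\ww$. It is bounded by \eqref{eq:det}, and the cofactor of $G(\bb,\ww)$ in it is bounded below. By induction on the length, $G(\bb,\ww)$ is bounded in terms of $\ww-\bb$ alone. A high power of $\nabla_{13}\nabla_{24}$ takes any monomial into the span of the edge monomials. By boundedness we get $\nabla_{13}\nabla_{24}\tG=0$ identically, that is, $(u-v)^2\tG=0$. So $\nabla_{13}^2\tG=\nabla_{24}^2\tG=0$, and by boundedness again $G$ is translation invariant. Sheffield's theorem gives $\mu=\mu_z$.
\end{proof}

\subsection{The commutators have rank one}

In this subsection and the next, the sequence is nondegenerate. By Lemma \ref{lem:negl}, no nonzero polynomial in $u$ alone or in $v$ alone annihilates the limit of $M$. We start with a Harnack inequality.

\begin{lemma}\label{lem:harnack}
The norms of a site kernel on two sufficiently large windows are comparable, uniformly in the site and in large $N$. On each such window,
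\begin{equation}\label{eq:lower}
|\pr\psi\phi|\ge c\|\psi\|\|\phi\|\quad\text{if $\phi$ or $\psi$ is a site kernel},\qquad\qquad \sum_{\TT_i}\|\phi_t\|\|\psi_t\|\le C .
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi=\phi_p$. In each cell choose a unit vector $\lambda$ that is annihilated by the first kernel, starting from $p$, that does not vanish on the cell. By the sign rule and Lemma \ref{lem:sign}(2), the terms of \eqref{eq:I} have one sign at $\lambda$. With Lemma \ref{lem:sign}(3) we get, for admissible $i$ and every edge $\bb\ww$,
\begin{equation}\label{eq:T}
|\phi(\bb)|\,|Z_i(\lambda,\ww)|\le C\sum_{\TT_i}|\pr{\psi_t}\phi|\,|\phi_t(\lambda)|\le C|\phi(\zeta_i\lambda)| .
\end{equation}

Suppose that $\phi(g)/\phi(\bb)\to0$ for all $g\in L(D)$ and all $\bb$ in a connected set $B$. In the limit, the functionals $Z_i(\cdot,h)$ with $h\in L(\sup B+\one)$ then vanish at $\lambda$ in each cell of $L(D-\one)$. By Lemma \ref{lem:alg} they are all proportional there. Using two values of $i$, we find a polynomial $\ell\neq0$ of degree at most one with
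\begin{equation}\label{eq:van}
M\big(\ell(u)g(u)h(v)\big)=0\qquad\text{for } g\in L(D-\one),\ h\in L(\sup B+\one),
\end{equation}
whenever the left side is defined. This is impossible in two situations. If both spaces contain a sufficiently large fixed window, then it is excluded by compactness in $\ell$. If $D$ and $\sup B$ are infinite in the same three coordinates, then it makes $M$ negligible.

Now let $\phi$ be bounded on $L(r\one)$, with $r$ large. Let $D$ be maximal such that $\phi$ is bounded on each element of $L(D)$. If some $D_k$ is finite, let $B$ consist of the monomials in $L(D+\ee_k)\setminus L(D)$ for all such $k$. This set is connected and $|\phi|\to\infty$ on it. We are in the first situation if there are several such $k$, and in the second if there is only one. Hence $\phi$ is bounded on every window, and the norms are comparable.

Next normalize $\phi$ and let $B$ be the support of its limit, which is connected. If the $k$-th coordinate of $\sup B$ is finite, then the limit vanishes on a space $L(D)$ in which only $D_k$ is finite. Two such spaces with different $k$ span $\mathcal R$. So there is only one such $k$, and we are in the second situation. Hence the white vertices adjacent to $B$ span $\mathcal R$. By compactness, for each window there is a finite set of edges such that
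\[
\|\phi\|\|\chi\|\le C\sum_{\bb\ww}|\phi(\bb)\chi(\ww)|\qquad\text{for all functionals }\chi .
\]
Lemma \ref{lem:sign}(3) now gives the first bound in \eqref{eq:lower}. The flow of a term on an edge is a difference of two values of $H_t$. At each face $\sum|H_t|$ is bounded, by \eqref{eq:flux} and Lemma \ref{lem:finite}. This gives the second bound.
\end{proof}

Fix a large window. Let $\phi_{\rm left}$ be the nonzero kernel of a present site on the left side that is nearest to the midpoint of that side. If there is none, take the first nonzero $\phi_k$ after the midpoint. We scale it to norm one. Define $\phi_{\rm right}$, $\phi_{\rm top}$, $\psi_{\rm left}$ and so on in the same way, and use the same names for the limits.

List the terms of $\TT_2\cup\TT_4$ along the period that starts at the right midpoint. For $y_t\neq0$, the wedge $\psi_t\wedge\psi_{\rm right}$ has constant sign, while $\phi_t\wedge\phi_{\rm left}$ changes sign together with $y_t$. So \eqref{eq:D} and Lemma \ref{lem:alg}(1) give the main estimate
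\begin{equation}\label{eq:J}
\sum_{\TT_2\cup\TT_4}|y_t|\,\dist(\phi_t,\R\phi_{\rm left})\,\dist(\psi_t,\R\psi_{\rm right})\le C,
\end{equation}
and the same with left and right exchanged. The constant depends only on the window and on the size of $\tG$ on a slightly larger window.

The terms with small $y_t$ need another estimate. By \eqref{eq:D}, $\sum\omega_t\phi_t\otimes\psi_t\to(f(u)-f(v))\tG\ne0$. So \eqref{eq:III} and \eqref{eq:lower} give $|\pr{\psi_q}{\phi_p}|\ge c\delta^{-1}\|\psi_q\|\|\phi_p\|$ when $p$ and $q$ are within $\delta N$ of the same midpoint. Wedging \eqref{eq:I} with $\phi_p$ gives
\begin{equation}\label{eq:wedge}
\sum_{\TT_i}|\pr{\psi_t}{\phi_p}|\dist(\phi_t,\R\phi_p)\le C\|\phi_p\|\qquad\text{for admissible }i .
\end{equation}
Therefore the terms of $\TT_2\cup\TT_4$ on the left side satisfy
\begin{equation}\label{eq:B}
\sum_{|y_t|\le\delta N}\|\psi_t\|\dist(\phi_t,\R\phi_{\rm left})\le C\delta .
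\end{equation}

\begin{proposition}\label{prop:rank}
The limit of $M$ has rank one, say $M=\xi\otimes\eta$. Put $\phi_{\alpha_i}=\xi/(u-\alpha_i)$ and $\psi_{\alpha_i}=\eta/(\alpha_i-v)$. Each $\TT_i$ splits into \emph{light} and \emph{heavy} terms. For the light terms, $\sum\|\phi_t\|\|\psi_t\|\to0$ on every window. The heavy terms are multiples of $(\phi_{\alpha_i}+o(1))\otimes(\psi_{\alpha_i}+o(1))$. Their coefficients, which we call masses, have one sign and sum to $m_i+o(1)$.

For $i=2,4$, the mean of $y_t/N$ with respect to these masses tends to zero. The kernels $\phi_{\rm left}$ and $\phi_{\rm right}$ tend to multiples of $\phi_{\alpha_2}$ and $\phi_{\alpha_4}$ in some order, and likewise for $\psi$.
\end{proposition}
\begin{proof}
Give each $t\in\TT_2\cup\TT_4$ the weight $|\kappa_t|\|\phi_t\|\|\psi_t\|$. Let $\nu$ be the limiting distribution of $y=y_t/N$ and of the two boundary kernels of $t$, scaled to norm one. It is a finite measure by \eqref{eq:lower}, and by \eqref{eq:D}
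\begin{equation}\label{eq:mean}
\int y\,\phi\otimes\psi\,\dd\nu=0 .
\end{equation}
Write $\parallel$ for proportionality. By \eqref{eq:J}, almost every point with $y\ne0$ satisfies
\[
(\phi\parallel\phi_{\rm left}\text{ or }\psi\parallel\psi_{\rm right})\quad\text{and}\quad(\phi\parallel\phi_{\rm right}\text{ or }\psi\parallel\psi_{\rm left}).
\]
By \eqref{eq:B}, almost every point with $y=0$ satisfies
\begin{equation}\label{eq:atoms}
\phi\otimes\psi\parallel\phi_{\rm left}\otimes\psi_{\rm left}\quad\text{or}\quad\phi\otimes\psi\parallel\phi_{\rm right}\otimes\psi_{\rm right}.
\end{equation}
Let $V$ be the space of all functionals $Z_4(\cdot,h)$. The corresponding space for $Z_2$ is $\zeta_2V$. If $V$ is finite dimensional then $V\ne\zeta_2V$, since otherwise a polynomial would annihilate $M$. So on a large window $\nu$ is not carried by a single line of $\phi$, nor by a single line of $\psi$.

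We claim that $\phi_{\rm left}\nparallel\phi_{\rm right}$. Suppose that both are proportional to $\phi_0$. The set $X_1=\{\phi\nparallel\phi_0\}$ has positive measure. On it $y\ne0$ and $\psi\parallel\psi_{\rm left}\parallel\psi_{\rm right}=:\psi_0$. Likewise $X_2=\{\psi\nparallel\psi_0\}$ has positive measure, and on it $y\neq0$ and $\phi\parallel\phi_0$. Lemma \ref{lem:sign}(2), applied at both midpoints, shows that each of $X_1$ and $X_2$ lies in only one of the halves $y>0$ and $y<0$. Say that $X_1$ lies in $y>0$. By \eqref{eq:mean}, the form $Y=\int_{y>0}y\,\phi\otimes\psi\,\dd\nu$ then equals $\phi_0\otimes\chi$ for some $\chi$.

Suppose that $X_2$ lies in $y>0$. The minor of $Y$ on a pair of cells is $\frac12\iint yy'(\phi\wedge\phi')(\psi\wedge\psi')\,\dd\nu\,\dd\nu'$. The integrand has one sign, and for suitable cells it does not vanish on $X_1\times X_2$. So $Y$ has rank at least two. Suppose instead that $X_2$ lies in $y<0$. Wedging with a point of $X_2$ shows that $\psi$ is constant on $y>0$, including its sign. So the wedge of $Y$ with $\phi_0$ is not zero. Both cases contradict $Y=\phi_0\otimes\chi$, and the claim follows. In the same way $\psi_{\rm left}\nparallel\psi_{\rm right}$.

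Hence \eqref{eq:atoms} holds almost everywhere. In each of its two cases $\phi\otimes\psi$ has constant sign, as we see by wedging with the kernels at the opposite midpoint. The window was arbitrary, so $\dim(V+\zeta_2V)\le2$, and therefore $\dim V=1$. Thus $Z_2$ comes from one case of \eqref{eq:atoms} and $Z_4$ from the other. We obtain the heavy terms by letting the window grow slowly. The statement on the mean follows from \eqref{eq:mean}.
\end{proof}

\subsection{Asymptotics of the site kernels}

A sequence of present sites has \emph{label} $a$ if a multiple of $\phi_p$ converges to a functional $\phi_a$ with $(u-a)\phi_a=\xi$. A sequence of absent sites has label $b$ if a multiple of $\psi_q$ converges to some $\psi_b$ with $(b-v)\psi_b=\eta$. Labels are unique, because no polynomial annihilates $\xi$ or $\eta$. We call these multiples the \emph{normalized} kernels and write $\beta(q,p)$ for their pairing. The \emph{position} of a sequence of sites is its limit on the boundary of $[-1,1]^2$ after division by $N$.

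\begin{proposition}\label{prop:labels}
For large $N$, all site kernels and all pairings $\pr{\psi_q}{\phi_p}$ are nonzero. Every sequence of sites has a label $a$, which depends only on its position $(x,y)$. This dependence is a homeomorphism onto $\R\cup\{\infty\}$, and
\begin{equation}\label{eq:pos}
x+yf(a)=0 .
\end{equation}
If $p$ and $q$ have labels $a$ and $b$, then $1/\beta(q,p)\to b-a$. If both have the same position in the interior of the top side, then
\begin{equation}\label{eq:micro}
(x_p-x_q)\,\beta(q,p)/N\to f'(a).
\end{equation}
An exchange of two sites preserves nondegeneracy.
\end{proposition}

Equation \eqref{eq:pos} is the equation of the characteristics in the theory of limit shapes \cite{KO}. It assigns the labels $\alpha_i$ to the four midpoints.

\begin{proof}
Until Step 6 we consider only sites whose kernels are nonzero on a large window.

\emph{Step 1. If $p$ and $q$ have labels $a$ and $b$, then $\vartheta=\lim1/\beta(q,p)$ is $0$, $(b-a)/2$ or $b-a$.} By \eqref{eq:lower}, $\vartheta$ is finite. After the exchange \eqref{eq:exch} the limit of $M$ is
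\[
M'=r(u,v)\,\phi_a\otimes\psi_b,\qquad r=(u-a)(b-v)-\vartheta(u-v).
\]
The imaginary part of $r(u,\bar u)$ is $(b-a-2\vartheta)\,\mathrm{Im}\,u$. So unless $2\vartheta=b-a$, the function $r$ is generic and the new sequence is nondegenerate. By Proposition \ref{prop:rank}, $r$ must then factorize, and this means $\vartheta\in\{0,b-a\}$. If $\vartheta=b-a$, then
\begin{equation}\label{eq:new}
\xi'=\frac{u-b}{u-a}\,\xi,\qquad\eta'=\frac{v-a}{v-b}\,\eta,
\end{equation}
and the two exchanged sites keep their labels.

\emph{Step 2. Heavy terms are of kind (A), and no regular top site has label $\alpha_2$ or $\alpha_4$.} Suppose that a top site $p$ has label $\alpha_i$ with $i\in\{2,4\}$. Wedge \eqref{eq:II} with $\phi_p$, and also with $\phi_{\rm top}$. Both times the terms have one sign, and the two kernels have independent limits. So
\[
\sum|\omega_t|\,\|\phi_t\|\,|\pr{\psi_t}{\phi_p}|\le C\|\phi_p\|.
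\]
A positive fraction of the mass of $\TT_i$ has $y_t\le N/2$. Hence some heavy $t\in\TT_i$ off the top side has a bounded normalized pairing with $p$. By Step 1, $\psi_t$ is not a site kernel. So $t$ is of kind (C) and lies on the bottom side. But all terms of kind (C) in $\TT_i$ lie on one side. Therefore $p$ cannot itself belong to a heavy term of kind (C). By symmetry there are no heavy terms of kind (B) or (C). The same argument now excludes $p$ altogether.

\emph{Step 3. Labels exist.} Suppose that the limit of $\phi_p/\|\phi_p\|$ is not proportional to any $\phi_{\alpha_i}$. By \eqref{eq:wedge}, for two values of $i$ there is a heavy term whose absent site $q$ satisfies $|\pr{\psi_q}{\phi_p}|\le C\|\psi_q\|\|\phi_p\|$. The two exchanges give limits
\[
\tG-\chi\otimes\psi_\alpha\qquad\text{and}\qquad\tG-c\chi\otimes\psi_{\alpha'},
\]
where $\alpha\ne\alpha'$ and $\chi\ne0$ is a limit of multiples of $\phi_p$. Their difference is $\chi\otimes\psi_\alpha$ times a nonzero function of $v$. If both were negligible, then $\chi\otimes\psi_\alpha$ and hence $\tG$ would be negligible. So one of them, say the first, is nondegenerate. Then
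\[
M'=(\xi-\chi)\otimes\eta-(u-\alpha)\chi\otimes\psi_\alpha
\]
has rank one. Hence $\xi$ is $\chi$ times a polynomial of degree at most one, and $p$ has a label.

\emph{Step 4. The heavy terms saturate \eqref{eq:I} and \eqref{eq:II}.} Let $\phi_p$ be normalized with label $a$, and let $i$ be admissible with $\alpha_i\ne a$. Note that
\[
\big(\zeta_i(u)-\zeta_i(a)\big)\phi_a=\frac{m_i}{\alpha_i-a}\,\phi_{\alpha_i}.
\]
Wedge \eqref{eq:I} with $\phi_p$. All terms have one sign. By Step 1, the normalized pairing of a heavy term with $p$ is asymptotically at least $1/|\alpha_i-a|$ in modulus. So the heavy terms alone already account for the left side. It follows that, outside a set of vanishing mass, their pairings tend to $1/(\alpha_i-a)$. Their sum tends to $(\zeta_i(u)-\zeta_i(a))\phi_a$, and
\begin{equation}\label{eq:sat}
\sum_{t\text{ light}}|\pr{\psi_t}{\phi_p}|\dist(\phi_t,\R\phi_p)\to0 .
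\end{equation}
The same argument applies to \eqref{eq:II}, because $y_t/N$ has mean zero. There the heavy terms sum to $(f(u)-f(a))\phi_a$, and \eqref{eq:sat} holds with the weights $|\omega_t|$.

\emph{Step 5. Positions of regular sites.} Let $p$ be a top site with label $a$. The kernels $\phi_{\rm left}$ and $\phi_{\rm right}$ separate $p$ from the bottom side and are not proportional to $\phi_a$. So by Lemma \ref{lem:sign}(2), no kernel on the bottom side tends to a multiple of $\phi_a$. If no regular site on the two vertical sides has label $a$, then by \eqref{eq:sat} the light terms of \eqref{eq:II} vanish in the limit, and \eqref{eq:pos} follows.

By Step 2 this applies when $a\in\{\alpha_1,\alpha_3\}$. So the heavy terms lie at the midpoints. By \eqref{eq:B}, those of $\TT_i$ and $\TT_{i+2}$ lie at opposite midpoints, up to a set of vanishing mass.

For any other $a$, use \eqref{eq:III} with a heavy $q$ at the top midpoint. Let $\alpha$ be its label, so that $f(\alpha)=0$. By Step 4 we can arrange that $\beta(q,p)\to1/(\alpha-a)$. Keeping only the heavy terms on the right and using Step 1, we get
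\[
\frac{|x|}{|\alpha-a|}\ge\sum_{i=2,4}\frac{|\kappa_im_i|}{|\alpha-\alpha_i||\alpha_i-a|}\ge\frac{|f(a)|}{|\alpha-a|}.
\]
Thus $|f(a)|\le|x|\le1$ on the horizontal sides. By rotation, $|f(a)|\ge1$ on the vertical sides. Hence \eqref{eq:pos} holds whenever $|f(a)|\neq1$, and $|f(a)|=1$ happens exactly at the corner positions.

It remains to select the root. Consider the product of the pairings of $p$ with two heavy terms at opposite midpoints. By Lemma \ref{lem:sign}(1), its sign tells on which side of these midpoints $p$ lies. By Step 4, this is the sign of $(\alpha_i-a)(\alpha_{i+2}-a)$. So $a$ lies in the arc between the labels of the two midpoints next to $p$. Since $f$ is monotone on each arc, we obtain the homeomorphism.

\emph{Step 6. Nothing vanishes.} Suppose that $\pr{\psi_q}{\phi_p}=0$, so that the exchanged graph has no perfect matching. By Hall's theorem there is a set $S$ of black vertices that has exactly $|S|$ neighbors in $\Lambda$ and is adjacent to $p$ but not to $q$. We may take $S$ connected through common neighbors. If its bounding box has $k$ columns and $l$ rows, then $S$ has at least $|S|+k+l+1$ neighbors in the lattice. So it is adjacent to $p$ and to at least $k+l+1$ absent sites. This forces the box to touch two opposite sides, say the vertical ones.

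By Hall's condition the box is adjacent to no further absent site. So all its neighbors in $\Lambda$ are matched into it. As it is not adjacent to $q$, it misses a horizontal side, say the bottom. An alternating path from a present top site cannot leave the box once it has entered. Hence such a site pairs to zero with all absent bottom sites. For the heavy terms this contradicts \eqref{eq:lower}.

If $\phi_p$ vanished on a large window, then the second inequality in \eqref{eq:T} would now give $\phi_t(\lambda)=0$ for all heavy terms with admissible $i$. Two of the $\phi_{\alpha_i}$ would be proportional, which is false.

\emph{Step 7. The pairings.} Exchange an absent corner with the present site of a heavy term given by Step 4. By \eqref{eq:new} both keep their labels. The site at the midpoint shows that the homeomorphism is unchanged. The corner is now regular, so its label is the one of its position.

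If $a=b$, then $1/\beta(q,p)\to0$ by Step 1. Let $a\ne b$, and exchange $p$ with a heavy site of label $\alpha\notin\{a,b\}$. Again the homeomorphism is unchanged, so $q$ still has label $b$. By \eqref{eq:exch}, its new kernel is asymptotic to $\psi_b-\beta(q,p)(\alpha-a)\psi_\alpha$. Comparing with $\eta'=\frac{v-a}{v-\alpha}\eta$ gives $\beta(q,p)\to1/(b-a)$. By Step 1, exchanges therefore preserve nondegeneracy.

Finally, \eqref{eq:micro} is the limit of \eqref{eq:III}. The heavy terms sum to $f'(a)$. In a light term one of the two kernels is a site kernel at a different position, so its normalized pairing is bounded. The sum over the other factors tends to zero by \eqref{eq:sat} and Step 5.
\end{proof}

\subsection{Proof of Theorem \ref{th:family}: existence}\label{sec:exist}

For $c\in\Z^4$ with $|c|=0$, the \emph{pinwheel square} $\Lambda^c$ of type $j=1$ has the following present sites: $x>c_1$ on the top, $y>c_2$ on the right, $x<-c_3$ on the bottom, and $y<-c_4-1$ on the left. Type $j=2$ is the rotated version, so we only treat $j=1$.

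Let $\Phi=E_{-c}$. Suppose that $i\in\{1,3\}$ and $E_{\bb-c}$ has no pole in $I_i$, or that $i\in\{2,4\}$ and $E_{c-\ww}$ has no pole in $I_i$. Then one integration in \eqref{eq:GPhi} leaves only the residue at $u=v$. The double integral becomes minus the integral \eqref{eq:Gz} along a path through $I_i$. Hence in these cases
\begin{equation}\label{eq:zero}
G_{1,\Phi}(\bb,\ww)=0\quad\text{unless $\ww-\bb$ lies in the $i$-th quadrant.}
\end{equation}
In particular $G_{1,\Phi}(\bb,\ww)=0$ if $\ww\in\Lambda^c$ and $\bb$ is an outer neighbor of a present site. Since $KG_{1,\Phi}=1$, it follows that $G=G_{1,\Phi}$ on $\Lambda^c$. Also by \eqref{eq:zero}, there are four quadrants that are frozen into the four brickworks. So for fixed $c$ the sequence is nondegenerate, and
\[
\xi(g)=\frac1{2\pi\ii}\oint_\Gamma E_{-c}\,g\,\dd u,\qquad\eta(h)=\frac1{2\pi\ii}\oint_{\Gamma'}E_c\,h\,\dd v .
\]

The only term of kind (A) on the top side belongs to $\TT_1$, and the only one on the right side to $\TT_2$. So the quarters of the boundary in the quadrants $1,2,3,4$ have labels in $I_1,I_4,I_3,I_2$. For a position that is not a midpoint we claim that
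\begin{equation}\label{eq:explicit}
\phi_a(g)=\frac1{2\pi\ii}\oint_\Gamma\frac{E_{-c}\,g}{u-a}\,\dd u,\qquad\psi_b(h)=\frac1{2\pi\ii}\oint_{\Gamma'}\frac{E_c\,h}{b-v}\,\dd v .
\end{equation}
Indeed, the two sides of the first formula differ by a multiple of the evaluation at $a$. Both vanish on the frozen quadrant opposite to the site, by \eqref{eq:zero} and Cauchy's theorem. So the multiple is zero. The second formula follows in the same way.

Now exchange $k$ present sites with $k$ absent sites, at distinct positions that are not midpoints. Let their labels be $a_r$ and $b_r$. The new inverse is a Schur complement, and by Proposition \ref{prop:labels} the matrix of normalized pairings tends to the Cauchy matrix $J_{sr}=1/(b_s-a_r)$. Cauchy's determinant gives
\[
\frac1{u-v}-\sum_{r,s}\frac{(J^{-1})_{rs}}{(u-a_r)(b_s-v)}=\frac1{u-v}\prod_r\frac{(u-b_r)(v-a_r)}{(u-a_r)(v-b_r)}.
\]
With \eqref{eq:explicit} we conclude that
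\begin{equation}\label{eq:rational}
G\to G_{j,\Phi},\qquad\Phi(u)=E_{-c}(u)\prod_{r=1}^k\frac{u-b_r}{u-a_r}.
\end{equation}
So this $G_{j,\Phi}$ is the kernel of a Gibbs measure. Every $\Phi\in\mathcal E_j$ is a limit of such functions, in the sense that $\Phi$ converges uniformly on $\Gamma$ and $1/\Phi$ on $\Gamma'$. Since limits of Gibbs measures are Gibbs measures, $\mu_{j,\Phi}$ exists.

\subsection{Proof of Theorem \ref{th:main}}\label{sec:main}

By Proposition \ref{prop:deg} it suffices to show that, for a nondegenerate sequence, the limit of $G$ is some $G_{j,\Phi}$. Let $\mathcal U$ be a ball around the limit of $\tG$, in the norm of an arbitrary large window. We take it so small that all sequences of squares with $\tG\in\mathcal U$ are nondegenerate. Proposition \ref{prop:labels} holds for each of these sequences, so its estimates are uniform. By \eqref{eq:exch} and \eqref{eq:micro}, there is a function $\varpi(\delta)$, tending to zero with $\delta$, such that the following holds in $\mathcal U$ for large $N$.
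\begin{itemize}
\item[(E1)] An exchange of two sites at distance at most $\delta N$ changes $\tG$ by at most $\varpi(\delta)$.
\item[(E2)] An exchange of adjacent sites within $\delta N$ of a midpoint changes $\tG$ by $O(1/N)$. For two such exchanges in the same square, on the same side and in the same direction, the changes differ by at most $\varpi(\delta)/N$.
\end{itemize}

A position other than a corner or a midpoint is a \emph{break} if it is the position of adjacent pairs of a present and an absent site, in both orders.

\begin{lemma}\label{lem:breaks}
If $\mathcal U$ is small enough, there is a constant $C_0$ with the following property. For every sequence in $\mathcal U$, the distances from the breaks to their nearest midpoints sum to at most $C_0$. Moreover, the two halves of a side cannot both contain an interval of positions in which all sites are present.
\end{lemma}
\begin{proof}
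Consider the top side and let $\alpha_i$ be the label of its midpoint. Let $\phi_p$ be normalized, with label $a$, at a position that is neither a corner nor the midpoint. Let $\sum'$ denote the sum over the terms of $\TT_i$ within a small macroscopic distance of $p$. The other light terms in \eqref{eq:I} vanish in the limit. For the kinds (A) and (C) this follows from \eqref{eq:sat}, since their labels differ from $a$. For the kind (B) it holds because the normalized pairings are bounded. By Step 4 above,
\begin{equation}\label{eq:local}
\zeta_i(a)\phi_p=G(\cdot,p-\theta_i)+\sum\nolimits'\phi_t\pr{\psi_t}{\phi_p}+o(1),
\end{equation}
where $G(\cdot,p-\theta_i)$ is scaled by the same factor as $\phi_p$.

If all sites near $p$ are present, then $G(\cdot,p-\theta_i)\sim\zeta_i(a)G(\cdot,p)$. Pair both kernels with a distant site. By Lemma \ref{lem:sign}(1), $\sgn\zeta_i(a)$ is the product of the signs $\sigma_k$ at two adjacent present sites. This product is constant along the side, whereas $\zeta_i(a)$ changes sign at $\alpha_i$. This proves the second claim.

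At a break choose $p$ such that $p-\theta_i$ is absent. Write each term as $m_t$ times a product of normalized kernels. Multiply \eqref{eq:local} by $u-a$, and use \eqref{eq:micro} with $|x_p-x_q|\ge1$. Together with \eqref{eq:pos} this gives
\[
\sum\nolimits'|x_t|\,|m_t|\ge\frac{|f(a)\zeta_i(a)|}{2|f'(a)|}\ge c>0 .
\]
Here $c$ does not depend on $a$, since $f$ has a simple zero at the pole $\alpha_i$ of $\zeta_i$. For any real $s$ we have
\[
(u-a)(u-\alpha_i)(\phi_a-s\phi_{\alpha_i})=\big(u-\alpha_i-s(u-a)\big)\xi,
\]
and the polynomial on the right takes the value $a-\alpha_i$ at $a$. The functionals $\xi$ and $u\xi$ are uniformly independent in a small $\mathcal U$. Hence $\dist(\phi_a,\R\phi_{\alpha_i})\ge c|a-\alpha_i|\,\|\xi\|$. In the same way $\dist(\psi_a,\R\psi_{\alpha_{i+2}})\ge c\|\eta\|$. So each break contributes at least $c|a-\alpha_i|$ to the rotated version of \eqref{eq:J}, and the first claim follows.
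\end{proof}

\emph{The boundary is close to a pinwheel.} Suppose that every neighborhood of some position, not a midpoint, contains unboundedly many present sites and unboundedly many absent sites. With at most $3k$ exchanges we can then create $k$ distinct breaks arbitrarily close to this position. By (E1) we stay in $\mathcal U$, and for large $k$ this contradicts Lemma \ref{lem:breaks}.

So each of the four quarters of the boundary between two midpoints has a prevailing status, with boundedly many exceptions in each compact part. Half of all sites are present, so ``present'' prevails in exactly two quarters. By Lemma \ref{lem:breaks} these two are opposite. This defines $j$.

Assign each corner to one of its sides, and sort the sites of each side by exchanges of adjacent sites. We arrive at a pinwheel square $\Lambda^c$ of type $j$, with $c=o(N)$. As usual, each side then encodes a Young diagram $\lambda$. An exchange of adjacent sites adds or removes one box. The number $|\lambda|$ of boxes is the total distance of the exceptional sites from the point where the status changes in $\Lambda^c$.

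\emph{The diagrams have $O(N)$ boxes.} Take a small $\delta$ such that no exceptional sites have a position at distance exactly $\delta$ from a midpoint. The sites within $\delta N$ of the midpoint of a side encode a diagram $\lambda^\delta$ in a rectangle with sides $(\delta+o(1))N$. We have $|\lambda|-|\lambda^\delta|=O(N)$.

Let $\lambda'$ be any diagram in this rectangle with $|\lambda'|=|\lambda^\delta|$. We can pass from $\lambda^\delta$ to $\lambda'$ by $|\lambda'\setminus\lambda^\delta|$ steps, each of which removes one box and adds another. By (E2), as long as we stay in $\mathcal U$, the total change of $\tG$ is at most
\begin{equation}\label{eq:cost}
\varpi(\delta)\,|\lambda'\setminus\lambda^\delta|/N .
\end{equation}

Suppose that $|\lambda|/N\to\infty$, and let $k=\lceil4C_0/\delta\rceil$. Extend the first $k$ rows of $\lambda^\delta$ to lengths $\delta_1N>\dots>\delta_kN$, with all $\delta_r$ just below $\delta$. Remove the same number of boxes from the other rows, which contain far more than $N$ boxes. The cost \eqref{eq:cost} is at most $k\delta\varpi(\delta)$, so for small $\delta$ we never leave $\mathcal U$. But we have created $k$ breaks at distance at least $\delta/2$ from the midpoint. This contradicts Lemma \ref{lem:breaks}. Hence $|\lambda|\le C_1N$ on all four sides.

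\emph{Identification of the limit.} On each side replace $\lambda^\delta$ by a diagram with the same number of boxes and at most $2C_1/\delta$ rows. Now only boundedly many sites differ from $\Lambda^c$. By (E1) we can move them slightly, so that their positions are distinct and are not midpoints. The parameter $c$ has not changed, and by \eqref{eq:cost} the total change of $\tG$ is $O(\varpi(\delta))$.

Boundedly many further exchanges lead to $\Lambda^c$, so the sequence $\Lambda^c$ is nondegenerate. For $\Lambda^c$, integration by parts gives
\[
M\Big(\Big(g'(u)-g(u)\sum_i\frac{c_i}{u-\alpha_i}\Big)h(v)\Big)=0 .
\]
If $c$ were unbounded, then dividing by its norm would give a nonzero rational function of $u$ that annihilates the limit of $M$. So $c$ is bounded, and hence constant for large $N$.

By \eqref{eq:rational}, the limit of the original $G$ is within $O(\varpi(\delta))$ of $G_{j,\Phi^\delta}$ for a rational $\Phi^\delta\in\mathcal E_j$. Here $c$ does not depend on $\delta$. Since $|\lambda|\le C_1N$, the distances of the $a_{i,r}$ and $b_{i,r}$ to $\alpha_i$ have a bounded sum. Order these points by decreasing distance, and let $\delta\to0$ along a sequence on which all of them and their summed distances converge. At the same time let the window grow slowly. Near $\alpha_i$ we have
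\[
\log\frac{u-b}{u-a}=\frac{a-b}{u-\alpha_i}+O\big(|a-\alpha_i|^2+|b-\alpha_i|^2\big),\qquad(-1)^{i-j}(a-b)\ge0 .
\]
So the part of the sum that is lost in the limit becomes a parameter $\gamma_i\ge0$. Thus $\Phi^\delta\to\Phi$ on $\Gamma$ and $1/\Phi^\delta\to1/\Phi$ on $\Gamma'$ for some $\Phi\in\mathcal E_j$. The limit of $G$ is $G_{j,\Phi}$, and Theorem \ref{th:main} follows from \eqref{eq:det}. \qed

\subsection{Proof of Theorem \ref{th:family}: extremality}

We compute the distribution $\mathcal S$ of $\mu_{j,\Phi}$. For $\Phi=1$ we have $M(gh)=(2\pi\ii)^{-2}\oint_\Gamma g\oint_{\Gamma'}h$. On a monomial $F_{n,\one}$ this vanishes unless the poles of one factor are $\alpha_1,\alpha_3$ and those of the other are $\alpha_2,\alpha_4$. In that case it has the same value for $j=1$ and $j=2$. Moreover $M$ vanishes on derivatives in $u$ and in $v$. So $(u-\bar u)\mathcal S$ is a constant $s$ on the upper half plane, and $s$ does not depend on $j$. The proof of Lemma \ref{lem:negl} shows that $s\ne0$, since pinwheels are nondegenerate.

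For rational $\Phi$, the forms $M$ for $\Phi$ and for $1$ differ by the factor $\Phi(u)/\Phi(v)$ after clearing denominators. By \eqref{eq:QF} and continuity we get, for all $\Phi\in\mathcal E_j$,
\[
(u-\bar u)\,\mathcal S=s\,\Phi(u)/\overline{\Phi(u)},\qquad\mathrm{Im}\,u>0 .
\]
As $\mathcal S$ has full support, no $T^n-1$ with $n\ne0$ annihilates it. So the measure is invariant under no translation. The formula determines $\Phi$ up to a constant. A function in both $\mathcal E_1$ and $\mathcal E_2$ is a monomial, and then the two pinwheels have different frozen quadrants. Hence the measures are distinct.

Now decompose $\mu_{j,\Phi}$ into extremal measures. By Theorem \ref{th:main} and Lemma \ref{lem:negl}, for each component the function $(u-\bar u)\mathcal S/s$ is zero or has modulus one. The average of these functions has modulus one. So almost all components have the same $\Phi$, and for $\Phi$ other than a monomial also the same $j$. For a monomial, the frozen quadrants fix $j$. Hence $\mu_{j,\Phi}$ is extremal. \qed

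\subsection{Proof of Corollary \ref{cor:AH}}

Apply Section \ref{sec:main}, along every ultrafilter, to the squares cut out by a typical tiling for $\mu_{j,\Phi}$. For all large $N$, all but $o(N)$ sites have the same status as in a pinwheel square of type $j$. Away from the diagonals and the axes, the two white vertices of a flip are sites with opposite status in the same quarter of one square or of two consecutive squares. So one of them is exceptional, and the flips have density zero. Herringbones have no flips. By Theorem \ref{th:main}, only the $\mu_z$ can occur in the extremal decomposition of a measure as in the corollary. \qed

\begin{thebibliography}{99}
\bibitem{Agg} A. Aggarwal, Universality for lozenge tiling local statistics, Ann. of Math. 198 (2023), 881--1012.
\bibitem{Aiz} M. Aizenman, Translation invariance and instability of phase coexistence in the two dimensional Ising system, Comm. Math. Phys. 73 (1980).
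\bibitem{BD} A. Borodin and M. Duits, Limits of determinantal processes near a tacnode, arXiv:0911.1980.
\bibitem{BF} A. Borodin and P. L. Ferrari, Anisotropic growth of random surfaces in $2+1$ dimensions, arXiv:0804.3035.
\bibitem{BO} A. Borodin and G. Olshanski, The boundary of the Gelfand--Tsetlin graph: a new approach, Adv. Math. 230 (2012).
\bibitem{BCT} C. Boutillier, D. Cimasoni and B. de Tili\`ere, Elliptic dimers on minimal graphs and genus 1 Harnack curves, arXiv:2007.14699.
\bibitem{BT} C. Boutillier and B. de Tili\`ere, Fock's dimer model on the Aztec diamond, arXiv:2405.20284.
\bibitem{CJY} S. Chhita, K. Johansson and B. Young, Asymptotic domino statistics in the Aztec diamond, arXiv:1212.5414.
\bibitem{CEP} H. Cohn, N. Elkies and J. Propp, Local statistics for random domino tilings of the Aztec diamond, Duke Math. J. 85 (1996).
\bibitem{Edr} A. Edrei, On the generating function of a doubly infinite, totally positive sequence, Trans. Amer. Math. Soc. 74 (1953).
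\bibitem{Hig} Y. Higuchi, On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model, in: Random Fields (Esztergom, 1979), North-Holland, 1981.
\bibitem{Ken} R. Kenyon, Local statistics of lattice dimers, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).
\bibitem{KLRR} R. Kenyon, W. Y. Lam, S. Ramassamy and M. Russkikh, Dimers and circle patterns, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{KO} R. Kenyon and A. Okounkov, Limit shapes and the complex Burgers equation, Acta Math. 199 (2007).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006).
\bibitem{Pro} J. Propp, Generalized domino-shuffling, Theoret. Comput. Sci. 303 (2003).
\bibitem{She} S. Sheffield, Random surfaces, Ast\'erisque 304 (2005).
\bibitem{Spe} D. E. Speyer, Variations on a theme of Kasteleyn, with application to the totally nonnegative Grassmannian, arXiv:1510.03501.
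\bibitem{Tho} E. Thoma, Die unzerlegbaren, positiv-definiten Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe, Math. Z. 85 (1964).
\bibitem{Thu} W. P. Thurston, Conway's tiling groups, Amer. Math. Monthly 97 (1990).
\bibitem{VK} A. M. Vershik and S. V. Kerov, Characters and factor representations of the infinite unitary group, Soviet Math. Dokl. 26 (1982).
\bibitem{Voi} D. Voiculescu, Repr\'esentations factorielles de type II$_1$ de $U(\infty)$, J. Math. Pures Appl. 55 (1976).
\end{thebibliography}

\end{document}
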